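\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Property}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rmk}{Remark}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\par\medskip}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbf D}
\newcommand{\bp}{\mathbf p}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
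\newcommand{\ra}{\rangle}
\newcommand{\vph}{\varphi}
\newcommand{\Op}{\mathrm{Op}}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\begin{center}
{\LARGE\sffamily Asymptotic completeness for integrable spin chains\\[.4ex]
and application to Zamolodchikov--Faddeev algebras}\\[6mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider an infinite spin chain whose translation invariant ground state is unique and gapped, and whose local charges are generated by the boost. For a nearest-neighbour chain, the second condition is just the conservation of the energy current. We prove that such a chain is asymptotically complete at all energies. We use no Bethe ansatz, no conserved particle number and no assumption on the spectrum above the gap.

We then show that particles on which the first four charges are linearly independent have elastic and factorized scattering. Their states form the Fock space of a Zamolodchikov--Faddeev algebra. The local charges are the hierarchy of this algebra, and the associated quantum group commutes with them.

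The results apply to the vacuum and kink sectors of the XYZ chain near its Ising limit, and of the massive XXZ ferromagnet at any anisotropy.
\end{abstract}

\section{Introduction}

This paper derives the particle description of a gapped integrable spin chain from its local conservation laws.

In \cite{Rag}, Ragoucy takes a unitary solution $R$ of the Yang--Baxter equation and its Zamolodchikov--Faddeev (ZF) algebra \cite{ZF}. Inside this algebra he constructs a quantum group which commutes with a hierarchy of Hamiltonians. He suggests that the known integrable systems, among them the XYZ model, are of this form, with the ZF generators creating the asymptotic states. To justify this for a local Hamiltonian, one has to prove that particles exist, that every state is a scattering state of these particles (asymptotic completeness), and that the scattering factorizes.

We prove the first two statements for every gapped integrable chain in the sense of definition \ref{d:chain} (theorem \ref{t:AC}). We prove the third one, and obtain the ZF algebra, for all particles whose dispersion law satisfies an explicit non-degeneracy condition (theorem \ref{t:ZF}). The main point is that a conserved energy current lets the energy play the role that mass plays in Galilean mechanics, whatever the dispersion laws are.

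Scattering states of gapped spin systems were constructed in \cite{BDN}, assuming an isolated mass shell. Their completeness was left open there (see also \cite{Dyb}). The proofs of $N$-body completeness \cite{SS,Graf,Der} use a quadratic dispersion law. For interacting chains, the completeness theorems known to us concern two particles \cite{GS}, or rest on explicit Bethe eigenfunctions above a ferromagnetic vacuum \cite{BT,BCPS}. The particle picture of the antiferromagnetic XXZ and XYZ chains is a hypothesis in \cite{DFJMN}. Lechner \cite{Lec} proves completeness for field theories which are built from a given factorizing $S$-matrix. The classical derivation of factorization \cite{Parke} takes the scattering theory for granted.

Section \ref{s:def} contains the definitions and basic estimates. In section \ref{s:mu} we construct the distribution of energy over asymptotic velocities, and in section \ref{s:AC} we deduce asymptotic completeness. Factorization, the ZF algebra and the quantum group are obtained in section \ref{s:fock}. Examples are given in section \ref{s:ex}, and open questions in section \ref{s:concl}.

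\section{Definitions and first properties\label{s:def}}

\subsection{Gapped integrable chains}

Let $\fA$ be the quasi-local algebra of a chain with $\CC^d$ at each site of $\ZZ$. We write $\fA_Y$ for the subalgebra of a set $Y$ and $\tau_x$ for the translations. Fix a local self-adjoint energy density $h$, and put $h_x=\tau_x(h)$. For any local $q$, set
\[
\delta_q(A)=\sum_x i[\tau_x(q),A],\qquad \delta_K(A)=\sum_x ix\,[h_x,A].
\]
The dynamics is $\alpha_t=e^{t\delta_h}$, and $\delta_K$ is the boost. Constants $C$ may change from line to line.

\begin{defi}[Gapped integrable chain]\label{d:chain}\hfill\\
The chain is gapped and integrable if the following two conditions hold.
\begin{itemize}
\item[(G)] Exactly one translation invariant state $\omega$ minimizes $\omega(h)$. In its GNS space $\cH$, the Hamiltonian satisfies $H\Omega=0$, and $H\geq m>0$ on $\cH'=\Omega^\perp$.
\item[(B)] There are self-adjoint $h^{(1)}=h,h^{(2)},\ldots$, with $h^{(n)}\in\fA_{[-Cn,Cn]}$ and $\|h^{(n)}\|\leq C^nn!$, whose derivations $\delta_n=\delta_{h^{(n)}}$ commute and satisfy $[\delta_n,\delta_K]=\delta_{n+1}$.
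\end{itemize}
\end{defi}

Both conditions are assumed up to the end of section \ref{s:fock}. We check in section \ref{s:ex} that (B) holds for every Hermitian chain built from a regular $R$-matrix of difference form.

The energy current is $j=\sum_{x\leq0<y}i[h_x,h_y]$, and $\delta_j=\delta_2$. Hence $u=\delta_h(j)$ is traceless and $\delta_u=0$. The translates of $u$ then sum to zero on a large ring. Expanding $u$ in a product basis shows that it is a lattice divergence. So there is a local self-adjoint $\pi$ such that
\begin{equation}\label{cont}
\delta_h(h_x)=j_{x-1}-j_x,\qquad \delta_h(j_x)=\pi_{x-1}-\pi_x .
\end{equation}

We use Lieb--Robinson bounds in the following form \cite{NSY}. For $A\in\fA_Y$ and every $l$, the operator $e^{t\delta_q}(A)$ lies within $C_l|Y|\,\|A\|\,r^{-l}$ of the algebra of the $(c_q|t|+r)$-neighbourhood of $Y$. Here $c_q\leq C\|q\|$ for self-adjoint $q$ of a given range. Put
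\[
\|A\|_{x,l}=\|A\|+\sup_r\,(1+r)^l\,\mathrm{dist}(A,\fA_{[x-r,x+r]}).
\]
The operators for which these norms are all finite form the algebra $\fA_\infty$ of almost local operators. Its bounded subsets are precompact. It is stable under the flows $e^{t\delta_q}$, the translations, and their averages against Schwartz functions. We set $\cD=\fA_\infty\Omega$.

A family $(A_x)_{x\in\ZZ}$ is \emph{uniform} if $\sup_x\|A_x\|_{x,l}<\infty$ for all $l$. A \emph{density} is a uniform family of self-adjoint operators $g_x$ with $g_x\Omega=0$.

Let $f$ be a real even Schwartz function of integral 1, with Fourier transform supported in $(-m,m)$. We apply the usual time averaging
\[
A\mapsto\int f(t)\,\alpha_t(A)\,dt-\omega(A)
\]
to $h^{(n)}$, $j$ and $\pi$, and keep the same letters. Their translates are now densities, and (\ref{cont}) still holds. The derivations $\delta_n$ are unchanged. So is $\delta_K$, since $\alpha_t\delta_K\alpha_{-t}=\delta_K+t\delta_2$ and $f$ is even. Thus $\omega$ is invariant under all these derivations.

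The flows $e^{t\delta_n}$ are therefore implemented by strongly commuting self-adjoint charges $H^{(n)}$, equal to $\sum_xh^{(n)}_x$ on the core $\cD$. We write
\[
H=H^{(1)},\qquad J=H^{(2)}=\sum_xj_x,\qquad \Pi=\sum_x\pi_x,
\]
and $T=e^{-iP}$ for the unitary implementing $\tau_1$.

\subsection{Excitations and blocks}

De Roeck, Fraas and Carvalho \cite{DFC} proved that a gapped ground state of a chain with bounded finite-range interactions is a pure product state composed with an automorphism $\beta$. This automorphism is generated in finite time by an exponentially decaying interaction.

So $\omega$ is a product state for the algebras $\fB_Y=\beta^{-1}(\fA_Y)$. By the Lieb--Robinson bounds for $\beta^{\pm1}$, the algebras $\fB_Y$ and $\fA_Y$ define the same uniform families, with equivalent systems of norms. We view $\cH$ as the infinite tensor product given by the $\fB_{\{x\}}$. This product structure need not be translation invariant.

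Let $n_Y$ be the projection onto the configurations with at least one excited (non-vacuum) site in $Y$. Put $N_Y=\sum_{x\in Y}n_{\{x\}}$ and $N=N_\ZZ$.

Contracting with the vacuum outside growing intervals, we expand any uniform family as
\[
A_x=\sum_{r\geq0}A_x^r,\qquad A^r_x\in\fB_{[x-r,x+r]},\qquad \|A^r_x\|\leq C_l(1+r)^{-l}.
\]
If $A_x\Omega=0$, then $A^r_x=A^r_x\,n_{[x-r,x+r]}$. If $\omega(A_x)=0$ for all $x$, then $A_x^r\Omega\perp A^r_y\Omega$ for $|x-y|>2r$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{basic}
\begin{gathered}
\sum_x|\la\phi,g_x\psi\ra|\leq C\|N^{1/2}\phi\|\,\|N^{1/2}\psi\|,\\
\sum_xb_x^*b_x\leq C^2N,\qquad
\Big\|\sum_xc_xA_x\Omega\Big\|\leq C\|c\|_{\ell^2}.
\end{gathered}
\end{equation}
Here $(g_x)$ is a density, and $(b_x)$, $(A_x)$ are uniform with $b_x\Omega=0$ and $\omega(A_x)=0$. In each case $C$ is controlled by one fixed norm of the family.

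A \emph{test function} is a smooth real function on $\RR$ which is constant near $+\infty$ and near $-\infty$. For a density and $t\geq1$ we define the quadratic forms
\[
G=\sum_xg_x,\qquad G_t(\vph)=\sum_x\vph(x/t)\,g_x .
\]

Given an integer $L$ and a shift $s\in\{0,\ldots,L-1\}$, cut $\ZZ$ into the blocks $B=[s+lL,s+(l+1)L)$. Attach a full copy of $\cH$ to each block, and let $\wh\cH_s$ be the tensor product of these copies with reference vector $\Omega$. The isometry $I_s:\cH\to\wh\cH_s$ moves the content of each block to the same sites of its own copy. We set
\[
I=L^{-1/2}\bigoplus_sI_s,\qquad \wh G=\sum_BG^{[B]},\qquad \wh G_t(\vph)=\sum_B\vph(y_B)\,G^{[B]},
\]
where $G^{[B]}$ acts on the copy attached to $B$ and $y_B=(\min B)/t$. The charges of the different copies commute exactly.

\begin{lem}\label{l:block}
For $(g_x)$ and $(b_x)$ as above, and $\varrho=L^{-1/2}+\|\vph'\|_\infty L/t$, one has
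\begin{align}
|\la\Psi,(\wh G_t(\vph)I-IG_t(\vph))\psi\ra|&\leq C\varrho\,\|\wh N^{1/2}\Psi\|\,\|N^{1/2}\psi\|,\label{bl1}\\
I^*\wh GI&\leq G+CL^{-1}N,\label{bl2}\\
\frac1L\sum_{s,x,B}\big\|(b_x^{[B]}I_s-1_{x\in B}I_sb_x)\psi\big\|^2&\leq CL^{-1}\|N^{1/2}\psi\|^2.\label{bl3}
\end{align}
\end{lem}
\prf
Consider a piece $g_x^r$ or $b_x^r$, supported in $Y=[x-r,x+r]$. On the range of $I_s$, it acts as zero in every copy whose block misses $Y$. We may therefore replace $\vph(y_B)$ by $\vph(x/t)$, at a cost $C\|\vph'\|_\infty(L+r)/t$.

If $Y$ lies in a single block, $I_s$ intertwines the piece exactly. This fails for a fraction at most $2r/L$ of the shifts. For those shifts we use $\wh N_YI_s=I_sN_Y$. Each of the two terms in (\ref{bl1}) is then bounded by
\[
CL^{-1/2}\|g^r_x\|\,\|\wh N_Y^{1/2}\Psi_s\|\,\|N_Y^{1/2}\psi\|.
\]
Each of the two terms in (\ref{bl3}) has $\ell^2$-norm in $B$ at most $\|b_x^r\|\,\|N_Y^{1/2}\psi\|$. Summing with the Cauchy--Schwarz inequality gives (\ref{bl1}) and (\ref{bl3}). For (\ref{bl2}), take $\Psi=I\psi$ and sum directly.
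\finprf

\begin{prop}[Energy controls the number of excitations]\label{p:peierls}\hfill\\
There is a constant $C$ such that $N\leq CH$.
\end{prop}
\prf
Each occupied copy has energy at least $m$, so (\ref{bl2}) gives
\begin{equation}\label{count}
m\sum_xn_{[x,x+L)}\leq LH+CN,
\end{equation}
with $C$ independent of $L$. Suppose that $\psi_l\in\cD$ satisfy $\la\psi_l,N\psi_l\ra=1$ and $\la\psi_l,H\psi_l\ra\to0$. On $\fA^\circ=\{A\in\fA_\infty:A\Omega=A^*\Omega=0\}$ define, along an ultrafilter,
\[
\lambda(A)=\lim_l\sum_x\la\psi_l,\tau_x(A)\psi_l\ra .
\]
This functional is finite by (\ref{basic}). It is positive and translation invariant, and $\lambda(h)=0$.

We claim that $\lambda$ is bounded. Truncate $\tau_x(A)$ to $[x-r,x+r]$. By (\ref{count}) the truncated terms contribute at most $C\|A\|$, uniformly in $r$. By (\ref{basic}) the contribution of the remainders tends to zero as $r\to\infty$.

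We claim also that $\lambda\neq0$. The set of all $\tau_{-x}(n_{\{x\}})$ is precompact in $\fA_\infty$. If $A_1,\ldots,A_M$ is a fine enough net in this set, then (\ref{basic}) gives $N\leq\sum_{x,i}\tau_x(A_i)+N/2$. Hence $\sum_i\lambda(A_i)\geq1/2$.

The closure of $\fA^\circ$ is a hereditary subalgebra of $\fA$. So $\lambda$ has a unique positive extension of the same norm, and by uniqueness this extension is translation invariant. After normalization it is a state with the same energy density as $\omega$; by (\ref{cont}), time averaging does not affect this quantity. It differs from $\omega$, which vanishes on $\fA^\circ$. This contradicts (G).
\finprf

Every $G_t(\vph)$ is thus form bounded by $H$. The norms of the averaged density $h^{(n)}$ exceed $C^nn!$ by at most a polynomial factor in $n$, so that
\begin{equation}\label{growth}
|H^{(n)}|\leq C^nn!\,H .
\end{equation}
We fix a constant $c$, larger than the Lieb--Robinson velocity of $\alpha_t$, such that $|J|\leq cH$.

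\begin{coro}\label{c:norm}
For $\zeta\in C_c^\infty(\RR)$,
\begin{gather*}
\|I\zeta(H)-\zeta(\wh H)I\|\leq CL^{-1/2},\\
\|I\zeta(H)G_t(\vph)\zeta(H)-\zeta(\wh H)\wh G_t(\vph)\zeta(\wh H)I\|\leq C\varrho .
\end{gather*}
\end{coro}
\prf
Let $\mathsf r=(H+1)^{-1}$ and $\hat{\mathsf r}=(\wh H+1)^{-1}$. By (\ref{bl1}), the operator $I\mathsf r-\hat{\mathsf r}I=\hat{\mathsf r}(\wh HI-IH)\mathsf r$ is $O(L^{-1/2})$, even as a map from the dual of the form domain of $H$ into the form domain of $\wh H$. A second use of (\ref{bl1}) gives $I\mathsf rG_t(\vph)\mathsf r-\hat{\mathsf r}\wh G_t(\vph)\hat{\mathsf r}I=O(\varrho)$. Finally, $\zeta(H)$ and $(H+1)\zeta(H)$ are $C_c^\infty$ functions of $\mathsf r$. The first estimate passes to such functions by Fourier transformation and Duhamel's formula.
\finprf

\subsection{Particles}

Let $\cD_0$ be the space of vectors of bounded energy in $\cD\cap\cH'$.

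\begin{prop}[Dispersion laws]\label{p:bands}\hfill\\
One can identify $\cH'$ with $L^2([0,2\pi],dp/2\pi;\cG)$, for a separable Hilbert space $\cG$, so that $T=e^{-ip}$ and the following holds. There is a spectral measure $\mathsf e(dz)$ on $\cG$, whose points $z$ label distinct real analytic functions $E_z:\RR\to[m,\infty)$, such that
\begin{equation}\label{fibre}
H^{(n)}(p)=\int k_z^{(n)}(p)\,\mathsf e(dz),\qquad k^{(n)}_z=(E_z\partial_p)^{n-1}E_z .
\end{equation}
The vectors of $\cD\cap\cH'$ are continuous in $p$. For every $p$, the values at $p$ of the vectors of $\cD_0$ are dense in $\cG$.
\end{prop}
\prf
For a finite-range interaction on $\ZZ$ whose terms grow at most linearly, the closure of the derivation generates an automorphism group \cite{BK}. Hence $K=\sum_xxh_x$ is essentially self-adjoint on $\cD$. On $\cD$ one has
\[
TKT^{-1}=K-H,\qquad e^{isH^{(n)}}Ke^{-isH^{(n)}}=K+sH^{(n+1)} .
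\]
So $i[F,K]=\sum_nH^{(n+1)}\partial_nF$ for every $C_c^\infty$ function $F$ of finitely many charges. In particular $K$ preserves $\cD_0$. On $\cD_0$, define the centre of energy $X=H^{-1/2}KH^{-1/2}$. It differs from $H^{-1}K$ by a bounded operator, and
\[
TXT^{-1}=X-1,\qquad i[F,X]=\mathcal YF,\qquad \mathcal Y=\sum_n\frac{k^{(n+1)}}{k^{(1)}}\frac{\partial}{\partial k^{(n)}} .
\]

The operator $X$ is essentially self-adjoint. Indeed, suppose $X^*u=\pm iu$, and put $u_r=\zeta(H/r)u$, where $\zeta\in C_c^\infty$ equals 1 near 0. Then $u_r\in D(K^*)=D(K)$. Approximating $u_r$ in the graph norm of $K$ and cutting off the energy shows that $u_r$ is in the domain of the closure of $X$. Since $[\zeta(H/r),X]=O(1/r)$, we get
\[
0=\mathrm{Im}\la u_r,Xu_r\ra=\pm\|u_r\|^2+O(1/r),
\]
so $u=0$. The same cutoffs show that $\cD\cap\cH'\subset D(X)$.

Let $\cG$ be the range of $1_{[0,1)}(X)$, and put
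\[
\psi(p)=\sum_xT^{-x}1_{[x,x+1)}(X)\,e^{-ipX}\psi .
\]
This map is unitary. It turns $T$ into $e^{-ip}$, and $X$ into $i\partial_p$ with a quasi-periodic boundary condition. Evaluation at $p$ maps $D(X)$ continuously onto $\cG$. This proves the last two assertions.

Take a point $k$ of the joint spectrum on $\cH'$, and put $\varepsilon(\theta)=\sum_nk^{(n+1)}\theta^n/n!$. By (\ref{growth}), $|\varepsilon/\varepsilon(0)-1|<1/2$ on a disc independent of $k$. On that disc $s=\int_0^\theta\varepsilon$ is injective, and its image contains a fixed disc. Now $\mathcal Y^l(1/k^{(1)})$ is the $l$-th derivative of $1/\varepsilon$ with respect to $s$ at $s=0$. By Cauchy's inequality it is at most $C^{l+1}l!$ in modulus.

It follows that $H(p)^{-1}$ is norm analytic in $p$, and that all its derivatives at a given point commute. So all the $H(p)^{-1}$ lie in the commutative $C^*$-algebra generated by the derivatives at $p=0$. Its characters $z$ are distinct analytic functions $F_z$ with $0\leq F_z\leq1/m$ and $|F_z'|\leq cF_z^2$. Such a function vanishes either nowhere or identically. The zero function carries no spectral measure, since $H^{-1}$ is injective. We put $E_z=1/F_z$, and (\ref{fibre}) follows from the form of $\mathcal Y$.
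\finprf

\begin{defi}[Particles]\label{d:part}\hfill\\
A band is an atom $z$ of $\mathsf e$; we write $\cG_z$ for its eigenspace. The one-particle space is
\[
\cH_1=\bigoplus_zL^2([0,2\pi];\cG_z).
\]
A particle of momentum $p$ has velocity $v=E_z'(p)$ and spectral parameter $k=(k^{(n)}_z(p))_{n\geq1}$. A band is regular if the functions $k_z^{(1)},\ldots,k_z^{(4)}$ are linearly independent.
\end{defi}

There are at most countably many bands. They may be embedded in the continuous spectrum, and they include all bound states. By analyticity, $z\mapsto k_z(p)$ is injective for each $p$.

\subsection{Products of distant states}

\begin{defi}\label{d:loc}
A bounded family of vectors $(\phi_t)$ is located in a compact set $D\subset\RR$ if, for each neighbourhood $O$ of $D$, there is a bounded family $A_t\in\fA_{tO}$ with $\phi_t-A_t\Omega\to0$ as $t\to\infty$. If $\phi_t$ and $\chi_t$ are located in disjoint sets and are approximated in this way by $A_t\Omega$ and $B_t\Omega$, with disjoint neighbourhoods, we set $\phi_t\odot\chi_t=A_tB_t\Omega$.
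\end{defi}

One may replace $\fA$ by $\fB$ in this definition. Location in $D$ then means that $n_{\ZZ\setminus tO}\,\phi_t\to0$ for each $O$, and $\odot$ is the juxtaposition of configurations. Hence $\odot$ is well defined and associative up to $o(1)$, and scalar products factorize asymptotically. We extend it by linearity and continuity to Hilbert tensor products.

\begin{lem}\label{l:flow}
Let $Q=\sum_na_nH^{(n)}$ be a finite real combination of charges, with Lieb--Robinson velocity $c_Q$.

(i) If $\phi_t$ and $\chi_t$ are located in sets at a distance larger than $2c_Q$, then
\[
e^{-itQ}(\phi_t\odot\chi_t)=e^{-itQ}\phi_t\odot e^{-itQ}\chi_t+o(1).
\]
For any disjoint sets, the same holds with $e^{-itQ}$ replaced by $T$, or by $e^{-isQ}$ with $s$ fixed.

(ii) Put $v_Q(k)=\sum_na_nk^{(n+1)}/k^{(1)}$. If $\phi\in\cH_1$, and $v_Q$ maps the spectral support of $\phi$ into a compact set $D$, then $e^{-itQ}\phi$ is located in $D$.
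\end{lem}
\prf
For (i), apply the automorphism to $A_tB_t$ and use the Lieb--Robinson bound.

For (ii), we may assume that $\phi$ lies in one band and has its momenta in a small interval. Then $e^{-itQ}\phi=e^{-itQ_z(P)}f(P)\phi$, where $Q_z=\sum_n a_nk_z^{(n)}$ and $f$ is a smooth cutoff. Replacing $\phi$ by a nearby local vector on the right-hand side makes an error which is small uniformly in $t$. The operator equals $\sum_xc_t(x)T^x$. By non-stationary phase, $c_t(x)$ decays rapidly for $x/t$ away from $Q_z'(\supp f)$. Finally $Q'_z=v_Q$.
\finprf

\section{Construction of the asymptotic energy distribution\label{s:mu}}

We write $\psi_t=e^{-itH}\psi$ and $\bD=\partial_t+i[H,\cdot\,]$. We will show that the distribution of energy in the variable $y=x/t$ has a limit. The scheme follows the $N$-body proofs of Graf \cite{Graf} and Derezi\'nski \cite{Der}. Here the masses are replaced by the energies of clusters, which are operators, and the number of clusters is not fixed.

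\subsection{Symbols}

In this section $L=\lceil t^{2/3}\rceil$, so that $\varrho=O(t^{-1/3})$. The commuting operators $H^{[B]}$ and $J^{[B]}$ define two random atomic measures,
\[
\mu=\sum_BH^{[B]}\delta_{y_B},\qquad w=\sum_B\big(J^{[B]}-y_BH^{[B]}\big)\delta_{y_B}.
\]
An atom has a position $y$, an energy $e\geq m$ and a current $j$, with $|j|\leq ce$. Let $\cL$ be the derivative along the flow which moves each atom by $\dot y=j/e-y$, with $e$ and $j$ fixed. In particular $\cL\mu(\vph)=w(\vph')$.

We say that a bounded family $A_t$ has the bounded family $\wh A_t$ as a \emph{symbol}, and write $A\sim\wh A$, if
\[
\|IA_t-\wh A_tI\|+\|IA_t^*-\wh A_t^*I\|=O(t^{-\epsilon})\quad\mbox{for some }\epsilon>0.
\]
Symbols add and multiply, and $A_t=I^*\wh A_tI+O(t^{-\epsilon})$.

Fix $E>0$. Let $\cM$ be the set of positive measures on $[-\infty,\infty]$ of mass at most $E+1$ which consist of atoms of mass at least $m$. It is weakly compact. Choose non-negative $\zeta_0,\zeta\in C_c^\infty(\RR)$ such that $\zeta_0=1$ on $[0,E]$, $\zeta_0=0$ on $[E+1,\infty)$, and $\zeta=1$ on $[0,E+1]$. In symbols they are evaluated at $\wh H=\mu(1)$. We write $\wt G=\zeta(H)G\zeta(H)$.

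A \emph{cylinder function} is a function $f(\mu)=F(\mu(\vph_1),\ldots,\mu(\vph_M))$ with $F\in C_c^\infty(\RR^M)$. These functions are dense in $C(\cM)$ and provide partitions of unity. Writing $F(u)=\int\check F(\xi)e^{i\xi\cdot u}d\xi$, we put
\[
\Op(f)=\zeta_0(H)\int\check F(\xi)\,e^{i\sum_l\xi_l\wt H_t(\vph_l)}\,d\xi,\qquad
W(\chi)=\wt J_t(\chi)-\wt H_t(y\chi)\quad(\chi\in C_c^\infty).
\]

\begin{lem}\label{l:symb}
One has $W(\chi)\sim\zeta^2w(\chi)$, $\ \Op(f)\sim\zeta_0f$ and $t\bD\,\Op(f)\sim\zeta_0\cL f$. Moreover
\begin{equation}\label{DW}
t\bD W(\chi)=-W(\chi)+\wt\Pi_t(\chi')-2\wt J_t(y\chi')+\wt H_t(y^2\chi')+O(t^{-1}).
\end{equation}
Finally, suppose that the symbol of $A$ is a function which vanishes whenever $\mu$ has an atom in $\supp\vph$. Then $A\wt G_t(\vph)\sim0$ and $\wt G_t(\vph)A\sim0$ for every density.
\end{lem}
\prf
The first two symbols and the last statement follow from corollary \ref{c:norm}, with Duhamel's formula for the exponential. Summation by parts in (\ref{cont}) gives $t\bD\wt H_t(\vph)=W(\vph')+O(t^{-1})$, and also (\ref{DW}). Insert the first of these relations in
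\[
\bD e^{iS}=i\int_0^1e^{iuS}(\bD S)\,e^{i(1-u)S}du .
\]
All the factors have commuting symbols, which yields $\zeta_0\cL f$.
\finprf

\subsection{A propagation estimate}

We have no control on the sign of the term $\wt\Pi$ in (\ref{DW}). We therefore use observables for which it acts only in empty regions.

\begin{defi}[Rigid functions]\hfill\\
Let $\cM_0\subset\cM$ be the open set of measures supported in $|y|<c+4$. A function $a$ on $\cM_0$ is rigid if each point has a neighbourhood (a chart) on which
\[
a=F\big(\mu(\chi_1),\ldots,\mu(\chi_M);\,\mu(y\chi_1),\ldots,\mu(y\chi_M)\big),
\]
with $F$ and the $\chi_i$ in $C_c^\infty$, and on which no measure has an atom in any $\supp\chi_i'$.
\end{defi}

Let $\partial_i$ be the derivative with respect to $\mu(y\chi_i)$. In a chart,
\begin{equation}\label{hess}
\cL a=\sum_i\partial_iF\,w(\chi_i),\qquad
a'':=\cL(a+\cL a)=\sum_{i,l}\partial_i\partial_lF\,w(\chi_i)\,w(\chi_l).
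\end{equation}
A smooth function of finitely many rigid functions is rigid.

\begin{lem}\label{l:graf}
Let $\eta>0$. There is a rigid function $f$, with $f''\geq0$, such that
\[
w(\chi)^2\leq C\|\chi\|_\infty^2\,f''
\]
whenever $\chi$ takes equal values at any two atoms closer than $\eta$. Moreover, for each test function $\vph$ there is a rigid $a_\vph$ with $|a_\vph-\mu(\vph)|\leq(E+1)\|\vph'\|_\infty\,\eta$.
\end{lem}
\prf
Consider $n$ points $y_i\in[-c-4,c+4]$, possibly coincident, with masses $e_i\geq m$ of sum at most $E+1$. For a set $S$ of points, let $e_S$ be its mass and $y_S$ its barycentre. For a partition $\cP$ of the points, and $\gamma>0$, put
\[
z_\cP=\sum_{S\in\cP}e_Sy_S^2-\gamma|\cP|
=\sum_ie_iy_i^2-\sum_{S\in\cP}\sum_{i\in S}e_i(y_i-y_S)^2-\gamma|\cP| .
\]
Suppose that $z_\cP$ is within $\gamma$ of the maximum. Comparison with the partition into points shows that the double sum is at most $(n+1)\gamma$. We fix $\gamma$ so small that all parts of such a $\cP$ have diameter less than $\eta$.

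A maximizer never separates coincident points. Indeed, let $i\in S$ and $l\in S'\neq S$ satisfy $y_i=y_l$, with $|y_i-y_{S'}|\leq|y_i-y_S|$. Moving $i$ to $S'$ with the old centres does not increase the double sum. Updating the centres can only decrease it. The total gain is strict unless $y_i=y_{S'}=y_S$. In that case, merging $S$ and $S'$ gains $\gamma$.

By compactness there are $\delta\in(0,\gamma)$ and $\eta'>0$ such that no partition within $\delta$ of the maximum separates points closer than $\eta'$. Let the $\xi_\cP$ be independent random variables with a common smooth density supported in $(-\delta/2,\delta/2)$. Put
\[
f=\mathbb E\max_\cP\,(z_\cP+\xi_\cP).
\]
This is a smooth convex function of the $z_\cP$. Its derivative $p_\cP$ with respect to $z_\cP$ is the probability that $\cP$ realizes the maximum. It vanishes unless $z_\cP$ is within $\delta$ of $\max z$.

Near a measure $\mu_0$, the atoms of $\mu$ form small groups around those of $\mu_0$. Only partitions into unions of groups contribute. So $f$ is a fixed smooth function of the masses and first moments of the groups, and it is rigid. The same holds for
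\[
a_\vph=\sum_\cP p_\cP\sum_{S\in\cP}e_S\,\vph(y_S),
\]
which approximates $\mu(\vph)$ as stated. Convexity gives
\[
f''\geq2\sum_\cP p_\cP\sum_{S\in\cP}w(S)^2/e_S .
\]
The function $\chi$ is constant on each part $S$ that occurs, and the Cauchy--Schwarz inequality ends the proof.
\finprf

Let $\vph_0\geq0$ be a test function equal to 0 for $|y|\leq c+2$ and to 1 for $|y|\geq c+3$. Let $\Theta=F(\mu(\vph_0))\geq0$, where $F=1$ near 0 and $F=0$ beyond $m/2$. Then $\Theta$ has compact support in $\cM_0$. Let $1_{\rm far}$ be the indicator of the event that $\mu$ has an atom with $c+2\leq|y|\leq c+3$. One has $|\cL\Theta|\leq C\,1_{\rm far}$.

Given a rigid function $a$, write $\Theta=\sum_\nu\Theta_\nu$ as a finite sum of cylinder functions with compact supports in charts $(F_\nu,\chi_{\nu i})$. Then $\Theta a=\sum_\nu\Theta_\nu F_\nu$ is a cylinder function.

\begin{prop}\label{p:conv}
For every rigid $a$, the operator $e^{itH}\Op(\Theta a)e^{-itH}$ converges strongly as $t\to\infty$.
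\end{prop}
\prf
Put
\[
M[a]=\Op(\Theta a)+\sum_{\nu,i}\Op(\Theta_\nu\partial_iF_\nu)\,W(\chi_{\nu i}).
\]
We differentiate with lemma \ref{l:symb}. The three terms of (\ref{DW}) containing $\chi'_{\nu i}$ are removed by the factor $\Theta_\nu$. Hence
\begin{equation}\label{DM}
M[a]\sim\zeta_0\Theta(a+\cL a),\qquad
t\bD M[a]\sim\zeta_0\big(\Theta a''+(\cL\Theta)(a+\cL a)\big).
\end{equation}

By compactness there is $\eta>0$ such that, on $\supp\Theta_\nu$, all atoms are at a distance larger than $\eta$ from $\supp\chi'_{\nu i}$. Take $f$ from lemma \ref{l:graf} for this $\eta$. By (\ref{hess}), $|\Theta a''|\leq C\Theta f''$.

Let $\vph_1$ be an even test function which is constant for $|y|\leq c+1$, is non-increasing in $|y|$, and satisfies $|\vph_1'|\geq1$ for $c+2\leq|y|\leq c+3$. Since $|j|\leq ce$, we have $\cL\mu(\vph_1)\geq m\,1_{\rm far}$. So, for a large constant $\Lambda$, the bounded family $\Phi=M[f]+\Lambda\,\Op(\mu(\vph_1))$ satisfies
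\[
t\bD\Phi\sim\sigma,\qquad \sigma\geq\zeta_0\,(\Theta f''+1_{\rm far})\geq0 .
\]
The error $O(t^{-1-\epsilon})$ in $\bD\Phi$ is integrable. Integrating the expectation of $\bD\Phi$, we obtain
\begin{equation}\label{kato}
\int_1^\infty\|\sigma^{1/2}I\psi_t\|^2\,\frac{dt}t\leq C\|\psi\|^2\qquad(\psi\in\cH).
\end{equation}

The second symbol in (\ref{DM}) is bounded in modulus by $C\sigma$. Hence
\begin{equation}\label{two}
|\la\phi_t,\bD M[a]\,\psi_t\ra|\leq\frac Ct\,\|\sigma^{1/2}I\phi_t\|\,\|\sigma^{1/2}I\psi_t\|+Ct^{-1-\epsilon}\|\phi\|\,\|\psi\| .
\end{equation}
Integrate from $t_1$ to $t_2$, use (\ref{kato}), and take the supremum over unit vectors $\phi$. This shows that $e^{itH}M[a]\psi_t$ converges.

By the Lieb--Robinson bound, $\psi_t$ is located in $[-c,c]$ for every $\psi$. So $1_{\rm far}I\psi_t\to0$. The operator $\bD(t\,\Op(\Theta a))-M[a]$ has symbol $\zeta_0a\,\cL\Theta$, so it tends to zero on $\psi_t$. Thus the derivative of $t\,e^{itH}\Op(\Theta a)\psi_t$ converges. Integrating and dividing by $t$ gives the result.
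\finprf

\begin{theo}\label{t:mu}
There is a projection valued measure on $\cH$, describing a random finite atomic measure $\mu^+$ on $[-c,c]$ with atoms of mass at least $m$, such that
\begin{equation}\label{muplus}
a(\mu^+)=\mbox{\rm s-}\!\lim_{t\to\infty}e^{itH}I^*a(\mu)\,I\,e^{-itH}
\end{equation}
for every continuous $a$ which vanishes for large total mass. It has the following properties.

(i) $\mu^+$ commutes with $T$ and with the charges.

(ii) For $D$ compact, $\supp\mu^+\subset D$ in the state $\psi$ if and only if $\psi_t$ is located in $D$.

(iii) $\mu^+(1)=H$ and $\mu^+(y)=J$. For $\psi$ of bounded energy,
\begin{equation}\label{second}
\la\psi,\mu^+(y^2)\psi\ra=\lim_{t\to\infty}\frac2{t^2}\int_0^t(t-s)\,\la\psi_s,\Pi\psi_s\ra\,ds .
\end{equation}
\end{theo}
\prf
Choose $E$ so large that $a=\zeta_0a$. We have $(1-\Theta)I\psi_t\to0$. By lemma \ref{l:graf}, rigid functions approximate $a$ uniformly on $\supp\Theta$. So the limit exists by property \ref{p:conv}. It is multiplicative in $a$, because symbols multiply and cylinder functions are dense. It equals $a(H)$ when $a$ depends only on the total mass. We thus have a non-degenerate $*$-representation, that is, a projection valued measure. By corollary \ref{c:norm}, $\la\psi_t,H_t(\vph)\psi_t\ra\to\la\psi,\mu^+(\vph)\psi\ra$ for $\psi$ of bounded energy.

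(i) The symbol of $\wt H^{(n)}$ commutes with $\mu$. Also $[T,\wt H_t(\vph)]=O(1/t)$.

(ii) If $\psi_t$ is located in $D$, then (\ref{muplus}) vanishes on $\psi$ for each $a$ which vanishes on the measures supported near $D$. Conversely, assume $\supp\mu^+\subset D$; we may take $\psi$ of energy at most $E$. Let $\vph\geq0$ vanish near $D$ and equal 1 outside $O$. Choose a cylinder function $f$ which equals 1 on the measures supported in $D$, and 0 on those with an atom in $\supp\vph$. Then $\Op(f)\psi_t-\psi_t\to0$, while $\wt N_t(\vph)\Op(f)\sim0$. Hence $\la\psi_t,N_t(\vph)\psi_t\ra\to0$.

(iii) By density we may take $\psi\in\cD_0$. Put $Z_l(t)=\sum_xx^l\la\psi_t,h_x\psi_t\ra$. The terms with $|x|>(c+1)t$ decay rapidly, so $t^{-l}Z_l\to\la\psi,\mu^+(y^l)\psi\ra$. By (\ref{cont}), $Z_1'=\la\psi,J\psi\ra$ and $Z_2''=2\la\psi_t,\Pi\psi_t\ra$.
\finprf

\subsection{Splitting a state at an empty velocity}

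For an open set $O\subset\RR$, let $\cH(O)$ be the spectral subspace where $\supp\mu^+\subset O$.

\begin{theo}\label{t:split}
Let $O_1,\ldots,O_n$ be disjoint open intervals. Suppose that in the state $\phi_i$ the measure $\mu^+$ is supported in a compact subset of $O_i$. Then the limit
\[
\phi_1\times\cdots\times\phi_n=\lim_{t\to\infty}e^{itH}\big(e^{-itH}\phi_1\odot\cdots\odot e^{-itH}\phi_n\big)
\]
exists. It extends to a unitary map from $\bigotimes_i\cH(O_i)$ onto $\cH(\bigcup_iO_i)$. Under this map the measures $\mu^+$ add, the charges add, and the operators $T$ multiply.
\end{theo}
\prf
By iteration, it is enough to treat the two half-lines $y<v$ and $y>v$.

Two copies of the chain form a gapped integrable chain on $\cH\otimes\cH$. We give it the doubled product structure and apply the preceding results to it. Its measure $\mu^+$ is the sum of the measures of the two copies. Let $V_x$ be the unitary which exchanges the two copies on all sites to the right of $x$. Given $\delta>0$, let $\kappa$ be a smooth function which increases from 0 to 1 inside $(v-\delta,v+\delta)$, and put
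\[
V(t)=\sum_x\big(\kappa((x+1)/t)-\kappa(x/t)\big)V_x .
\]

The operator $V_x$ commutes with every $n_Y$. It commutes with the piece $h^r_y$ unless $[y-r,y+r]$ contains both $x$ and $x+1$. Also $V_{x-1}-V_x=n_{\{x\}}(V_{x-1}-V_x)n_{\{x\}}$. Summing by parts in $\partial_tV$ and arguing as for (\ref{basic}), we get
\begin{equation}\label{DV}
|\la\phi,t\bD V\,\psi\ra|\leq C\|N^{1/2}\phi\|\,\big(\|N_t(\chi)^{1/2}\psi\|+t^{-1}\|N^{1/2}\psi\|\big),
\end{equation}
where $\chi\geq0$ equals 1 near $[v-\delta,v+\delta]$ and is supported in $(v-2\delta,v+2\delta)$.

Taking a smooth function of some $a_\vph$ of lemma \ref{l:graf}, we find a rigid $a$ with two properties. It vanishes near every measure with an atom in $[v-2\delta,v+2\delta]$. It equals 1 on the measures with no atom in $(v-3\delta,v+3\delta)$. Let $A$ be one of $\Op(\Theta a)$, $M[a]$, or their images under $t\bD$. By (\ref{DV}) and the last part of lemma \ref{l:symb},
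\[
(t\bD\wt V)\,A\sim0 .
\]

Next, $IV_x=\wh V_xI$. Here $\wh V_x$ is the full exchange in the factors attached to the blocks to the right of $x$, and is $V_x$ in the factor attached to the block of $x$. Where the blocks meeting $t[v-\delta,v+\delta]$ are empty, $\wh V_x$ is independent of $x$ in this interval. There it is a unitary $\wh V$ which commutes with $\mu$ and $w$. So multiplying $A$ by $V$ or by $\wt V$ just multiplies its symbol by $\wh V$.

The estimate (\ref{two}) therefore holds for $\wt VM[a]$. The end of the proof of property \ref{p:conv} then shows that $e^{itH}V\,\Op(\Theta a)e^{-itH}$ converges strongly. Its limit commutes with $\mu^+$.

Let $\Xi$ have energy at most $E$, and no atom of $\mu^+$ in $(v-3\delta,v+3\delta)$. By theorem \ref{t:mu}, $V\,\Op(\Theta a)\Xi_t-V_{\lfloor vt\rfloor}\Xi_t\to0$. Letting $\delta\to0$ and $E\to\infty$, we find that
\[
V^+=\mbox{s-}\!\lim e^{itH}V_{\lfloor vt\rfloor}e^{-itH}
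\]
exists on the subspace where $\mu^+(\{v\})=0$. It is a unitary involution of this subspace and commutes with $\mu^+$.

For $\phi_1$ and $\phi_2$ as in the statement, $V^+(\phi_1\otimes\phi_2)=(\phi_1\times\phi_2)\otimes\Omega$. This proves existence, isometry and the additivity of $\mu^+$. Conversely, let $\psi\in\cH(\RR\setminus\{v\})$ and $\Xi=V^+(\psi\otimes\Omega)$. Asymptotically, $\Xi_t$ has no excitation of the first copy to the right of $vt$, and none of the second copy to the left. Formula (\ref{muplus}), applied to each copy, gives $\Xi\in\cH(y<v)\otimes\cH(y>v)$. Since $V^+\Xi=\psi\otimes\Omega$, the map is onto. The statements on the charges and on $T$ follow from lemma \ref{l:flow}(i).
\finprf

\section{Application to asymptotic completeness\label{s:AC}}

Let $\cH_*$ be the subspace where $\mu^+$ has exactly one atom. On it, the position of the atom is $J/H$, and $\mu^+(y^2)=J^2/H$. Theorem \ref{t:split} builds all of $\cH$ from $\cH_*$. It remains to show that the states of $\cH_*$ are particles, and not clusters which spread at a sublinear rate. As in $N$-body theory \cite{Der}, such clusters can live only at thresholds. We prove this by a concentration-compactness argument.

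For $\zeta$ as in section \ref{s:mu}, the bounded operator $\wt\Pi$ commutes with $T$ and preserves $\cD_0$. By property \ref{p:bands}, its fibres $\wt\Pi(p)$ can be taken strongly continuous in $p$.

\begin{lem}\label{l:virial}
Let $z$ be a band and suppose $E_z(p)<E$. The compression of $\wt\Pi(p)$ to $\cG_z$ is at least $E_z(p)E_z'(p)^2$.
\end{lem}
\prf
Let $\psi(p)=f(p)\xi$, with $\xi\in\cG_z$ and $f$ supported where $E_z<E$. Then $\la\psi_s,\Pi\psi_s\ra$ does not depend on $s$. By (\ref{second}) it equals $\la\psi,\mu^+(y^2)\psi\ra$. This is at least $\la\psi,J^2H^{-1}\psi\ra$, by the Cauchy--Schwarz inequality for the measure $\mu^+$. The claim follows for almost every $p$, and then for every $p$ by continuity.
\finprf

\begin{prop}[Thresholds]\label{p:thr}\hfill\\
Let $(p,k)$ belong to the joint spectrum of $P$ and the charges on $\cH_*$. Then there are $n\geq1$, bands $z_i$ and momenta $p_i$ such that
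\begin{equation}\label{thr}
p=\sum_{i=1}^np_i\ \ (\mathrm{mod}\ 2\pi),\qquad k=\sum_{i=1}^nk_{z_i}(p_i),\qquad E'_{z_1}(p_1)=\cdots=E'_{z_n}(p_n).
\end{equation}
\end{prop}
\prf
Fix $E>k^{(1)}$. Take unit vectors $\psi_l\in\cH_*$ whose spectral supports shrink to $(p,k)$. By (\ref{second}), after evolving each of them for a suitable time, we have
\begin{equation}\label{upper}
\limsup_l\,\la\psi_l,\Pi\psi_l\ra\leq (k^{(2)})^2/k^{(1)} .
\end{equation}

\emph{Step 1: decomposition into bounded clusters.} Let $\nu_l(L)$ be the mean number of occupied blocks of length $L$ in the state $\psi_l$, averaged over the shifts. It is bounded by property \ref{p:peierls}, and it does not increase when $L$ is doubled. Along a subsequence, $\nu_l(L)\to\nu(L)$ for each dyadic $L$. Choose dyadic lengths $L_l\to\infty$ so slowly that $\nu_l(L_l)\to\inf\nu$. From now on, $I\psi_l$ is defined with $L=L_l$.

For dyadic $D$, the probability that some block contains two occupied sub-blocks of length $D$ is at most $\nu_l(D)-\nu_l(L_l)$. Its limit is small when $D$ is large. So, with high probability, the content of every block has diameter less than $D$.

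Let $\cH_D\subset\cH'$ be spanned by the configurations of diameter less than $D$. It has an orthonormal basis $A_{x,i}\Omega$, given by finitely many uniform families, where $x$ is the leftmost excited site. Take a finite net in the precompact set $\{\tau_{-x}(A_{x,i})\}$ and use the third bound of (\ref{basic}). We find that every unit vector of $\cH_D$ is within $\epsilon$ of a sum $\sum_ic_i(P)\phi_i$. Here the $\phi_i\in\cD\cap\cH'$ form a fixed finite set and the $c_i$ are bounded in $L^2$. The functions $\phi_i(p)$ are continuous. Hence there is a finite rank projection $\mathsf f$ in $\cG$ with $\|(1-\mathsf f)|_{\cH_D}\|\leq2\epsilon$.

List the occupied copies in $I\psi_l$ from left to right, and trace out the shift and the labels of the blocks. This gives positive operators $\rho_{l,n}$ on $\cH'^{\otimes n}$, $n\geq1$, of total trace 1. By corollary \ref{c:norm}, the joint distribution of the $\wh H^{(r)}$ in $I\psi_l$ concentrates at $k$. In particular only $n\leq E/m$ matter.

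The projections $\mathsf f$ show that no mass is lost in a weak limit. So along a further subsequence there are measures $\mathsf m_n$ on $[0,2\pi]^n$, of total mass 1, and density matrices $\rho(\bp)$ on $\cG^{\otimes n}$, such that
\begin{equation}\label{limit}
\tr(\rho_{l,n}F)\longrightarrow\int\tr\big(\rho(\bp)F(\bp)\big)\,d\mathsf m_n(\bp)
\end{equation}
for every bounded, weakly continuous operator function $F$.

\emph{Step 2: charges and velocities.} Apply (\ref{limit}) to $F=\exp(iu\sum_iH^{(r)}(p_i))$. We find that, almost everywhere, $\rho(\bp)$ lives in the joint eigenspace of the operators $\sum_iH^{(r)}(p_i)$ with eigenvalue $k$.

The equation $\sum_ik_{z_i}(p_i)=k$ determines each $z_i$ from the others. By Fubini's theorem, the eigenspace is therefore the sum of the spaces $\cG_{z_1}\otimes\cdots\otimes\cG_{z_n}$ over the tuples of \emph{bands} which solve this equation. Two such tuples differ in at least two places. So $\sum_i\wt\Pi(p_i)$ has no matrix element between them.

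By lemma \ref{l:virial}, on the space of a tuple with energies $e_i$ and velocities $v_i$, this operator is at least
\[
\sum_ie_iv_i^2=\frac{(k^{(2)})^2}{k^{(1)}}+\sum_ie_i\Big(v_i-\frac{k^{(2)}}{k^{(1)}}\Big)^2 .
\]
By corollary \ref{c:norm} and (\ref{limit}), its expectation in the limit state is $\lim\la\psi_l,\Pi\psi_l\ra$. Comparing with (\ref{upper}), we see that only tuples with equal velocities occur.

\emph{Step 3: momentum.} This needs an argument, because the product structure is not translation invariant. Let $\bp^0$ satisfy $\sum_ip_i^0\neq p$ modulo $2\pi$. Take any $\phi_i\in\cD_0$ with momenta in small arcs around $p^0_i$, and put $\phi(\bp)=\bigotimes_i\phi_i(p_i)$.

By filtering in space and time we can write $\phi_i=b_i^*\Omega$. Here $b_i\in\fA_\infty$ lowers the energy and kills $\Omega$, and $b_i^*$ transfers momenta close to $p_i^0$. Put $b_{i,x}=\tau_x(b_i)$. For large $l$, conservation of momentum gives
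\begin{equation}\label{zero}
\la\Omega,b_{1,x_1}\cdots b_{n,x_n}\psi_l\ra=0\quad\mbox{for all }x_1,\ldots,x_n .
\end{equation}
For $F(\bp)=|\phi(\bp)\ra\la\phi(\bp)|$, Parseval's identity gives
\[
\tr(\rho_{l,n}F)=\frac1{L_l}\sum_s\ \sum_{B_1<\cdots<B_n}\ \sum_{x_1,\ldots,x_n}
\big|\la\Omega,b_{1,x_1}^{[B_1]}\cdots b^{[B_n]}_{n,x_n}I_s\psi_l\ra\big|^2 .
\]

Move $I_s$ to the left, one factor at a time, using (\ref{bl3}). At each step, the factors on the left together with the vacuum define a map into $\ell^2$ of norm at most $\prod_i\sup_p\|\phi_i(p)\|$. The factors on the right lower the energy. By (\ref{basic}) and property \ref{p:peierls}, they satisfy
\[
\sum_{x_{i+1},\ldots,x_n}\|N^{1/2}b_{i+1,x_{i+1}}\cdots b_{n,x_n}\psi_l\|^2\leq C .
\]
The last term obtained is (\ref{zero}). Hence $\tr(\rho_{l,n}F)=O(1/L_l)$.

For a countable family of choices of the $\phi_i$, the vectors $\phi(\bp)$ are total in $\cG^{\otimes n}$ at every $\bp$ near $\bp^0$. So $\mathsf m_n$ vanishes near $\bp^0$. Together with step 2, this shows that (\ref{thr}) is satisfied at almost every $\bp$.
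\finprf

\begin{lem}\label{l:star}
One has $\cH_*\subset\cH_1$.
\end{lem}
\prf
We show that, outside a countable set of $p$, only countably many $k$ satisfy (\ref{thr}). We may fix the bands $z_i$. Since $E_z\geq m$ on $\RR$, either $E_z$ is constant or the analytic function $E_z'$ is not constant.

If one of the bands is constant, the common velocity is 0. Each non-constant band then has finitely many admissible momenta, and each constant band has a fixed $k_z$. So $k$ takes finitely many values.

Otherwise, the solutions of $E'_{z_1}(p_1)=\cdots=E'_{z_n}(p_n)$ form countably many points and analytic arcs, the arcs being parametrized by the common velocity. On each arc, $\sum_ip_i$ is either constant or takes each value at most countably often. This proves the claim.

Now $z\mapsto k_z(p)$ is injective. So for $\psi\in\cH_*$ and almost every $p$, the measure $\la\psi(p),\mathsf e(dz)\psi(p)\ra$ lives on a countable set. This means that $\psi\in\cH_1$.
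\finprf

Let $\mathcal F^\pm$ be the subspace of $\bigoplus_{n\geq0}\cH_1^{\otimes n}$ where $\pm v_1<\cdots<\pm v_n$.

\begin{theo}[Asymptotic completeness]\label{t:AC}\hfill\\
In every gapped integrable chain, the limits
\[
W^\pm(\phi_1\otimes\cdots\otimes\phi_n)=\lim_{t\to\infty}e^{\pm itH}\big(e^{\mp itH}\phi_1\odot\cdots\odot e^{\mp itH}\phi_n\big)
\]
exist for one-particle vectors with disjoint and ordered velocity supports. They extend to unitary operators
\[
W^\pm:\mathcal F^\pm\longrightarrow\cH ,
\]
which carry $T^{\otimes n}$ to $T$ and the sums of the one-particle charges to the $H^{(r)}$. For almost every $p$, the operator $H(p)$ has no singular continuous spectrum, and its eigenvectors span the fibre of $\cH_1$.
\end{theo}
\prf
Consider first the sign $+$, with $\cH_*$ in place of $\cH_1$. The measure $\mu^+$ has finitely many atoms, which can be enclosed in disjoint rational intervals. By theorem \ref{t:split}, the subspace with exactly one atom in each $O_i$, and none elsewhere, is the image of $\bigotimes_i(\cH_*\cap\cH(O_i))$. These maps agree on overlaps and intertwine $\mu^+$. They therefore combine into one unitary operator onto $\cH$.

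By lemma \ref{l:star}, the factors are particles. For $n\geq2$ the velocities are distinct, so the map $(p_i)\mapsto(\sum_i p_i,\sum_i E_{z_i}(p_i))$ is a submersion. The joint spectral measure of $(P,H)$ on these sectors is then absolutely continuous in the plane. On $\cH_1$ it lives on countably many curves. Hence $\cH_1=\cH_*$, and the last assertion follows as well.

For the sign $-$, apply the result to the complex conjugate chain. It satisfies (G), and it satisfies (B) with the densities $(-1)^{n-1}\overline{h^{(n)}}$.
\finprf

\begin{rmk}\rm
The Haag--Ruelle creation operators of \cite{BDN} have polynomially bounded norms and are localized up to rapidly decreasing errors. So when they exist, they produce the same states as $W^\pm$. The theorem also covers embedded bands, and it shows that bands exist.
\end{rmk}

\section{Fock space and factorized scattering\label{s:fock}}

Let $\cH_1^\reg$ be the sum of the regular bands, and let $S=(W^+)^*W^-$ be the scattering operator. It is unitary by theorem \ref{t:AC}. On each band we use the rapidity $\theta$, defined by $dp=E_z\,d\theta$. Then
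\begin{equation}\label{shift}
\frac{d}{d\theta}\big(p,k^{(1)},k^{(2)},\ldots\big)=\big(k^{(1)},k^{(2)},k^{(3)},\ldots\big)=k .
\end{equation}
We write $k'=dk/d\theta$. Whether a band is regular can be read from any one of its parameters $k$, by analyticity.

\begin{lem}\label{l:gen}
For almost all momenta of particles in regular bands, the velocities are distinct, the sequences $k_1,k_2,k_3$ are linearly independent, and the sequences $k_1,k_1',k_2,k_2'$ are linearly independent.
\end{lem}
\prf
By analyticity it is enough to find one point for each condition. The values of $k$ on a regular band span a space of dimension at least 4, which settles the first two. For the third, choose $k_1$ and $k_1'$ independent, and let $\bar k_2$ be the class of $k_2$ modulo their span. If $\bar k_2\wedge\bar k_2'$ vanished identically, then $\bar k_2$ would stay on a line. The values of $k_2$ would span at most three dimensions, which is excluded.
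\finprf

\begin{prop}[Elastic scattering]\label{p:el}\hfill\\
$S$ maps the regular two-particle subspace of $\mathcal F^-$ onto that of $\mathcal F^+$. On it, $Sf(k_1,k_2)=f(k_2,k_1)S$ for every bounded Borel function $f$.
\end{prop}
\prf
Fix two incoming regular bands. Take a small open box of momenta on which $k_1,k_1',k_2,k_2'$ are independent and $(P,H)$ are coordinates. Such boxes cover almost all incoming momenta. Suppose that $S$ connects this box to an open box of outgoing momenta in $n$ arbitrary bands, with parameters $\ell_1,\ldots,\ell_n$. We have $n\geq2$, since $W^+$ and $W^-$ agree on $\CC\oplus\cH_1$.

Conservation of $(P,H)$ expresses the incoming rapidities $\theta_1,\theta_2$ as analytic functions of the outgoing rapidities $\vartheta_1,\ldots,\vartheta_n$, on an open set. All the other charges are conserved on a subset of positive measure. By analyticity they are conserved on a connected component. Differentiating there with (\ref{shift}), we get
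\[
\ell_i=\alpha_ik_1+\beta_ik_2,\qquad \alpha_i=\partial\theta_1/\partial\vartheta_i,\quad\beta_i=\partial\theta_2/\partial\vartheta_i .
\]
Differentiate again with respect to $\vartheta_l$, for $l\neq i$. The coefficients of $k_1'$ and $k_2'$ give
\[
\alpha_i\alpha_l=\beta_i\beta_l=0 .
\]
No $\ell_i$ vanishes. Hence $n=2$, one $\ell_i$ is a multiple of $k_1$, and the other is a multiple of $k_2$. The relation $\ell_1+\ell_2=k_1+k_2$ and the order of the velocities then force $(\ell_1,\ell_2)=(k_2,k_1)$. In particular the outgoing bands are regular.

The boxes can be taken arbitrarily small, which gives the intertwining relation. The same argument applies to $S^{-1}$.
\finprf

On $\cH_1^\reg\otimes\cH_1^\reg$, define $\check R=S$ where $v_1>v_2$, and $\check R=S^{-1}$ where $v_1<v_2$. This is a unitary involution. We write $\check R_i$ for its action on the factors $i$ and $i+1$.

\begin{prop}[Factorization]\label{p:fact}\hfill\\
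The $\check R_i$ define a unitary representation of the permutation group on $(\cH_1^\reg)^{\otimes n}$. On regular incoming $n$-particle states, $S$ is the action of the longest permutation.
\end{prop}
\prf
We use the idea of \cite{Parke}, which is to separate the collisions by a higher charge. Fix $k_1,\ldots,k_n$ with decreasing velocities, any three of them independent. Choose a finite combination $Q$ of charges such that no three of the points $(v_H(k_i),v_Q(k_i))$ are collinear. This only excludes finitely many hyperplanes of coefficients. Put
\[
Q_u=-\cos u\;H+\sin u\;Q,\qquad 0\leq u\leq\pi .
\]
Each pair of the velocities $v_{Q_u}(k_i)$ crosses exactly once, and no three of them meet.

Enclose each crossing value of $u$ in a short interval, and then subdivide the rest of $[0,\pi]$ finely. We obtain points $0=u_0<\cdots<u_M=\pi$ with the following property. At each step the particles form groups, which are single particles or crossing pairs. The velocities of different groups are separated by more than twice the Lieb--Robinson velocity of $Q_{u_{l+1}}-Q_{u_l}$. Choose neighbourhoods $O_i$ of the $k_i$ so small that these inequalities, and the order of the velocities at each $u_l$, persist. We restrict the spectral parameter of particle $i$ to $O_i$.

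Say that $\Psi\in\cH$ has \emph{asymptote} $\Phi$ at $u_l$ if
\[
e^{-itQ_{u_l}}\Psi-\odot\big((e^{-itQ_{u_l}})^{\otimes n}\Phi\big)\to0 ,
\]
where the factors of $\Phi$ are listed by increasing $v_{Q_{u_l}}$. This makes sense by lemma \ref{l:flow}(ii). The vector $W^-\Phi$ has asymptote $\Phi$ at $u=0$, and $S\Phi$ at $u=\pi$. By lemma \ref{l:flow}(i), a step without crossing preserves the asymptote, in either direction.

Apply this first to two of the particles alone, starting from both ends. The state $W^-(\phi\otimes\chi)$ has asymptote $\phi\otimes\chi$ at each $u_l$ before their crossing, and $\check R(\phi\otimes\chi)$ at each $u_l$ after it.

Now consider a crossing step for $n$ particles. In the product at $u_l$, we may replace each crossing pair by $e^{-itQ_{u_l}}W^-(\phi\otimes\chi)$. Then apply lemma \ref{l:flow}(i) to the groups, and use the two-particle result at $u_{l+1}$. The asymptote is multiplied by the corresponding $\check R_i$. Thus $S$ is the product of the $\check R_i$ along a reduced word for the longest permutation.

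For $n=3$, replacing $Q$ by $-Q$ reverses the order of the three crossings. By lemma \ref{l:gen}, the sets $O_1\times O_2\times O_3$ cover almost all of the region $v_1>v_2>v_3$. Hence $(\check R_1\check R_2)^3=1$ on this region. Each $\check R_i$ conjugates $(\check R_1\check R_2)^3$ to its inverse, and the $\check R_i$ permute the six orderings transitively. So the relation holds everywhere. The other Coxeter relations are clear. The product found for $S$ is then independent of the reduced word, and lemma \ref{l:gen} extends the formula to all regular states.
\finprf

Diagonalize the charges on the regular one-particle space, $\cH_1^\reg=\int^\oplus\cV_k\,dk$. Let $\mathsf F$ be the flip of two factors. By property \ref{p:el}, $R=\check R\mathsf F$ is a measurable family of unitaries $R_{12}=R(k_1,k_2)$ on $\cV_{k_1}\otimes\cV_{k_2}$.

\begin{theo}[ZF algebra of a gapped integrable chain]\label{t:ZF}\hfill\\
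For almost all spectral parameters,
\begin{equation}\label{YBE}
R_{12}R_{13}R_{23}=R_{23}R_{13}R_{12},\qquad R_{12}R_{21}=1 .
\end{equation}
The incoming and the outgoing states of regular particles span the same space $\cH^\reg$. It is the Fock space, with vacuum $\Omega$, of the ZF algebra
\begin{equation}\label{ZF}
a_1a_2=R_{21}a_2a_1,\qquad a_1^\dag a_2^\dag=a_2^\dag a_1^\dag R_{21},\qquad a_1a_2^\dag=a_2^\dag R_{12}a_1+\delta_{12}.
\end{equation}
On this space,
\begin{equation}\label{hier}
H^{(n)}=\int dk\;k^{(n)}\,a^\dag(k)\,a(k).
\end{equation}
The vector $a^\dag(\phi_1)\cdots a^\dag(\phi_n)\Omega$ is the outgoing state of the $\phi_i$ if their velocities increase, and their incoming state if the velocities decrease. If all bands are regular, then $\cH^\reg=\cH$.
\end{theo}
\prf
The relations (\ref{YBE}) are the Coxeter relations of property \ref{p:fact}. Let $\mathsf P_n$ be the projection onto the invariant vectors in $(\cH_1^\reg)^{\otimes n}$. As in \cite{LM}, we define, for $\Psi$ in the range of $\mathsf P_n$,
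\[
a^\dag(\phi)\Psi=\sqrt{n+1}\,\mathsf P_{n+1}(\phi\otimes\Psi)=\frac1{\sqrt{n+1}}\sum_{i=0}^n\check R_i\cdots\check R_1(\phi\otimes\Psi).
\]
The operator $a(\phi)$ is its adjoint. The first two relations (\ref{ZF}) express invariance under $\check R_1$. The third one follows by separating the term $i=0$ from the others.

The permutations act simply transitively on the orderings of the velocities. So $\sqrt{n!}\,\mathsf P_n$ is unitary from the subspace of each ordering onto the range of $\mathsf P_n$. We identify $\sqrt{n!}\,\mathsf P_n\Phi$ with $W^+\Phi$, for regular $\Phi\in\mathcal F^+$. For regular $\Phi\in\mathcal F^-$, property \ref{p:fact} gives $\mathsf P_n\Phi=\mathsf P_nS\Phi$. So $\sqrt{n!}\,\mathsf P_n\Phi$ is identified with $W^+S\Phi=W^-\Phi$. Formula (\ref{hier}) is the additivity of the charges.
\finprf

This is the setting of \cite{Rag}, and the symmetry found there follows.

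\begin{coro}[Quantum group symmetry]\hfill\\
For almost every $k_0$ there is a unitary $\mathsf T_0=\mathsf T(k_0)$ on $\cV_{k_0}\otimes\cH^\reg$, acting trivially on the vacuum, such that
\[
\mathsf T_0\,a_1^\dag=a_1^\dag R_{01}\mathsf T_0,\qquad R_{00'}\mathsf T_0\mathsf T_{0'}=\mathsf T_{0'}\mathsf T_0R_{00'},\qquad[\mathsf T_0,H^{(n)}]=0 .
\]
\end{coro}
\prf
On $n$-particle states put $\mathsf T_0=R_{01}\cdots R_{0n}$. By (\ref{YBE}) it commutes with the $\check R_i$ and satisfies the second relation. The first relation follows from the definition of $a^\dag$. The third holds because $\mathsf T_0$ does not change the spectral parameters.
\finprf

\section{Examples\label{s:ex}}

\subsection{Chains built from an $R$-matrix}

Let $h$ be a Hermitian nearest-neighbour density. Suppose that a matrix $\mathcal R(u)$, holomorphic near $u=0$, satisfies $\mathcal R(0)=1$, $\mathcal R'(0)=ih$ and
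\begin{equation}\label{lat}
\mathcal R_{12}(u)\mathcal R_{23}(u+v)\mathcal R_{12}(v)=\mathcal R_{23}(v)\mathcal R_{12}(u+v)\mathcal R_{23}(u).
\end{equation}
This lattice matrix should not be confused with the scattering matrix $R$.

\begin{prop}\label{p:R}
Such a chain satisfies (B).
\end{prop}
\prf
It is classical that the logarithmic derivatives of the transfer matrix at $u=0$ are commuting local charges, and that, suitably normalized, they obey the boost recursion \cite{boost}. Since the recursion produces $*$-derivations, the densities may be replaced by their Hermitian parts. Only the bounds need a proof.

Let $\mathcal R_x$ act on the sites $x,x+1$. Up to signs, the densities are the derivatives at 0 of $q(u)=\lim_lq_l(u)$, where
\[
q_0=-i\mathcal R_0^{-1}\mathcal R_0',\qquad q_l=\mathcal R_l^{-1}q_{l-1}\mathcal R_l .
\]
The matrix $\mathcal R_l$ commutes with $q_{l-2}$. Hence $q_l-q_{l-1}=\mathcal R_l^{-1}[q_{l-1}-q_{l-2},\mathcal R_l]$, and $\|q_l-q_{l-1}\|\leq C(C|u|)^l$. So $q$ is holomorphic near 0, and its $n$-th derivative at 0 is supported in $[0,n+1]$. Cauchy's inequality gives the bound on the norms.
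\finprf

\begin{rmk}\rm
Hokkyo \cite{Hok} showed that conservation of the total energy current (the Reshetikhin condition) makes all the boost charges commute. Sanatani, Shiraishi and Ishii \cite{SSI} showed that, for a nearest-neighbour density, this condition implies the existence of a solution of (\ref{lat}).

Even a formal power series solution suffices here. Normalize it to have constant trace, which shifts $h$ by a constant, and differentiate (\ref{lat}) at $v=0$. This expresses $\mathcal R_{12}\mathcal R_{23}'-\mathcal R_{12}'\mathcal R_{23}$ as a polynomial in $\mathcal R$. The map $Y\mapsto Y_{23}-Y_{12}$ is injective on traceless matrices. So $\mathcal R$ solves a holomorphic differential equation, and the series converges.

Theorems \ref{t:AC} and \ref{t:ZF} thus hold for \emph{every nearest-neighbour chain which satisfies (G) and conserves its energy current}.
\end{rmk}

\subsection{The XYZ chain}

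The density
\[
-\sigma^z_0\sigma^z_1+J_x\sigma^x_0\sigma^x_1+J_y\sigma^y_0\sigma^y_1
\]
comes from Baxter's eight-vertex matrix \cite{Bax}, or from one of its degenerations. The antiferromagnet takes this form after flipping every second spin. The chain has two ordered vacua, so we pass to domain wall variables,
\[
\sigma^z_x\sigma^z_{x+1}\mapsto Z_x,\qquad\sigma^x_x\mapsto X_{x-1}X_x,
\]
where $X,Z$ are the Pauli matrices of a new chain. This is a translation covariant homomorphism on the algebra of local observables invariant under spin reversal. That algebra contains the densities of property \ref{p:R}. The relations in (B) state that certain local elements of it are divergences, so they are preserved. Hence (B) holds for
\begin{equation}\label{xyz}
h=-Z_0+J_xX_{-1}X_1-J_yX_{-1}Z_0X_1 .
\end{equation}
The vacuum sector consists of the states with an even number of walls, and the kink sector of those with an odd number.

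\begin{coro}
Theorems \ref{t:AC} and \ref{t:ZF} hold for the chain (\ref{xyz}) when $|J_x|$ and $|J_y|$ are small enough. They also hold when $J_x=J_y\in(-1,1)$.
\end{coro}
\prf
A weak finite-range perturbation of an on-site Hamiltonian with a non-degenerate ground state has a unique ground state, and this state is gapped \cite{Yar}. This gives (G) in the first case. In the second case,
\[
h+1=(1-Z_0)(1+J_xX_{-1}X_1)\geq(1-|J_x|)(1-Z_0),
\]
so (G) holds for the state with $Z_x=1$ at all sites.
\finprf

The second case is the massive XXZ ferromagnet, and it displays both kinds of bands. The magnon has $E(p)=4(1+J_x\cos p)$. For $J_x\neq0$, the function $k^{(n)}$ is a trigonometric polynomial of degree exactly $n$, so this band is regular. The static kinks of \cite{GW} form a constant band, which is not regular. Theorem \ref{t:AC} includes the scattering of magnons and their bound states on these kinks.

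\section{Conclusion and perspectives\label{s:concl}}

A unique gapped vacuum and a boost hierarchy of local charges force every state of a spin chain to be a scattering state. For regular particles, they also produce a unitary solution of the Yang--Baxter equation, its ZF algebra, the hierarchy (\ref{hier}) and the quantum group. The starting data of \cite{Rag} are thus obtained from the local Hamiltonian.

The method does not compute the bands or the matrix $R$. For the XYZ chain, we have not identified the bands with those of the Bethe ansatz \cite{JKM}, nor $R$ with the elliptic matrix expected in \cite{DFJMN,Rag}. For bands which are not regular, we prove completeness but not factorization. These are the bands whose energy, as a function of the rapidity, solves a linear differential equation of order at most three with constant coefficients.

The natural next step is the case of several vacua which cannot be merged by domain wall variables. The exchange operator of theorem \ref{t:split} would then have to keep track of the vacuum in each empty region. One expects the resulting ZF algebra to be of face type.

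\end{document}
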